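\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ddiv}{div}

\title{Termination of flips with arbitrary scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the termination of flips in dimension $n-1$ implies the termination of every Minimal Model Program with scaling for projective klt pairs of dimension $n$. The pair need not be pseudoeffective, and the scaling divisor need not be big. Without any assumption in lower dimensions, we show that every $K_X$-MMP on a variety of klt Calabi--Yau type terminates.
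\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the termination of flips for pairs whose log canonical divisor is not necessarily pseudoeffective. We prove an inductive statement which applies to every Minimal Model Program (MMP) with klt scaling, and we prove termination in all dimensions for pairs with a klt complement. We work over $\C$.

\subsection*{Previous work}
For effective pairs, termination in dimension $n$ follows from termination in lower dimensions by \cite{Bir07,HMX14}; see \cite{CT23} for generalised pairs. Lazi\'c and Xie \cite{LX25} single out the lack of a similar statement for non-pseudoeffective pairs as the main obstacle to an induction. They avoid such pairs by means of a conjecture on the Nakayama--Zariski decomposition.

Much has happened since. Termination has been proved for log canonical fourfolds with rational boundary \cite{OAI26b} and for Gorenstein terminal sixfolds \cite{Ji26}. In all dimensions it holds for klt pairs with big boundary \cite{Has26}, following the boundedness results of \cite{HQZ25}. Landi \cite{Lan26} established the lower semicontinuity of minimal log discrepancies, which is one of the two conjectures in Shokurov's approach \cite{Sho04}. Tran \cite{Tra26} obtained an inductive statement when the base of the maximal rationally connected fibration is a curve. For bases of higher dimension he needs additional conjectures on foliations, which he proves for fivefolds with rational coefficients.

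Now consider an MMP with scaling of a divisor $C$, and let $\lambda$ be the limit of the nef thresholds. Given the existence of minimal models, it terminates if $C$ is ample, or if $\lambda$ is not attained \cite{BCHM,Bir12}. These results leave open the case where $C$ is not big and the thresholds are eventually constant.

\subsection*{Dominated MMP}
The following notion treats this case and the pseudoeffective case together.

\begin{dfn}
Let $(X_1,B_1)$ be a projective $\Q$-factorial klt pair, and consider a $(K_{X_1}+B_1)$-MMP
\begin{equation}\label{eq:mmp}
(X_1,B_1)\overset{\pi_1}{\dashrightarrow}(X_2,B_2)\overset{\pi_2}{\dashrightarrow}(X_3,B_3)\overset{\pi_3}{\dashrightarrow}\cdots,
\end{equation}
where $\pi_i$ corresponds to an extremal ray $R_i$. The MMP is \emph{dominated} if there exists a divisor $\Delta_1\geq B_1$ such that $(X_1,\Delta_1)$ is klt, $K_{X_1}+\Delta_1$ is pseudoeffective, and the strict transforms $\Delta_i$ satisfy
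\[(K_{X_i}+\Delta_i)\cdot R_i\leq0\quad\text{for all }i.\]
\end{dfn}

The inequality is not strict, so a dominated MMP need not be an MMP for $(X_1,\Delta_1)$. For instance, if $K_{X_1}+\Delta_1\equiv0$, then every $(K_{X_1}+B_1)$-MMP is dominated. Our first result settles this case.

\begin{thm}\label{thm:CY}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair with $K_X+\Delta\equiv0$, and let $0\leq B\leq\Delta$. Then every $(K_X+B)$-MMP terminates. In particular, every $K_X$-MMP terminates.
\end{thm}

Here $K_X+B$ is not pseudoeffective unless $B=\Delta$. No divisor is assumed to be big, and $X$ need not be rationally connected.

\subsection*{The main result}

\begin{thm}\label{mainthm}
Assume the termination of flips for projective $\Q$-factorial dlt pairs of dimension at most $n-1$. Then every dominated MMP of a projective $\Q$-factorial klt pair of dimension $n$ terminates.
\end{thm}

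\begin{cor}\label{cor:scaling}
Under the same assumption, let $(X,B+C)$ be a projective $\Q$-factorial klt pair of dimension $n$, where $B,C\geq0$ and $K_X+B+C$ is nef. Then every $(K_X+B)$-MMP with scaling of $C$ terminates.
\end{cor}

The strategy is as follows. In Section~\ref{sec:moved} we refine Shokurov's argument to show that an infinite sequence of flips increases the log discrepancy of one fixed valuation infinitely often, while keeping it bounded. We may take the centre of this valuation to be a point. In Section~\ref{sec:specterm} we show that the point eventually lies on no effective divisor which is non-positive on the flips. This forces the dominating pair to have numerical dimension zero, and places the point outside the negative part of its Nakayama--Zariski decomposition.

The log discrepancy can then be computed on a Calabi--Yau pair. We do not know that such a pair has finitely many models. However, its boundary comes from the rationally connected factor of a fixed cover, and in Section~\ref{sec:CY} we show that this suffices to make the log discrepancies discrete.

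Our results fall short of the termination conjecture. We have no inductive statement for MMPs which are not dominated, so Theorem~\ref{mainthm} does not close the induction. Nor do we treat log canonical dominating pairs. The proofs combine known methods with three deep theorems from recent preprints, stated as Theorems~\ref{thm:lsc}, \ref{thm:good} and~\ref{thm:bounded}, and they depend on the correctness of those theorems.

\section{Preliminaries}\label{sec:prelim}

Varieties are normal and projective, and divisors have real coefficients. We follow the terminology of \cite{KM98}. For a divisor $D$ we set $|D|_\R:=\{G\geq0\mid G\sim_\R D\}$. An MMP contains only finitely many divisorial contractions. Thus, when proving termination, we may assume that all its steps are flips.

\subsection{Valuations and flips}
A \emph{valuation} means $m\ord_E$, where $E$ is a prime divisor over $X$ and $m\in\N$. We allow the trivial valuation, for which $m=0$. We write $A_{X,B}(v)$ for the log discrepancy of $v$. For an $\R$-Cartier divisor $G$ on a birational model of $X$, we write $v(G)$ for its order along $v$.

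Suppose that $(X,B)$ is klt, and fix a log resolution. Every $A_{X,B}(v)$ is then a non-negative integral combination of $1$ and of the log discrepancies of the prime divisors on this resolution. Call a subset of $\R$ \emph{locally finite} if it meets each bounded interval in a finite set. Thus, the log discrepancies of a fixed klt pair form a locally finite set.

Given a sequence of flips \eqref{eq:mmp}, we set $A_i:=A_{X_i,B_i}$. We say that $\pi_i$ \emph{moves} $v$ if the centre of $v$ is contained in the flipping locus, or equivalently in the flipped locus. By \cite[Lemma~3.38]{KM98} we have $A_{i+1}(v)\geq A_i(v)$, with strict inequality precisely when $\pi_i$ moves $v$.

Let $G_i$ be a divisor on $X_i$ with strict transform $G_{i+1}$. Over the base $Z_i$ of the flip we have $G_i\sim_{\R,Z_i}\mu_i(K_{X_i}+B_i)$ for some $\mu_i\in\R$, and therefore
\begin{equation}\label{eq:change}
v(G_i)-v(G_{i+1})=\mu_i\big(A_{i+1}(v)-A_i(v)\big).
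\end{equation}
The number $\mu_i$ depends only on $G_i\cdot R_i$, and $\mu_i\geq0$ if and only if $G_i\cdot R_i\leq0$.

\subsection{Results we use}
For a scheme-theoretic point $\xi$ other than the generic point, $\mld_\xi(X,B)$ is the minimum of the log discrepancies of the prime divisors with centre $\overline{\{\xi\}}$. If $V\subsetneq X$ is a subvariety with generic point $\xi$, then by \cite{Amb99} we have
\begin{equation}\label{eq:ambro}
\mld_x(X,B)=\mld_\xi(X,B)+\dim V\quad\text{for a general closed point }x\in V.
\end{equation}

\begin{thm}[{\cite[Theorem 1.1 and Corollary 1.4]{Lan26}}]\label{thm:lsc}
Let $(X,B)$ be a klt pair. Then $x\mapsto\mld_x(X,B)$ is lower semicontinuous on closed points, and $\mld_\xi(X,B)\leq\dim X$ for every $\xi$.
\end{thm}

\begin{thm}[{\cite{OAI26a,OAI26c}}]\label{thm:good}
A projective klt pair $(X,\Delta)$ with $K_X+\Delta$ pseudoeffective has a good minimal model.
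\end{thm}

The passage from rational to real coefficients in Theorem~\ref{thm:good} is standard; see \cite{Bir11,Has18}. If $X$ is $\Q$-factorial, such a model is reached by an MMP with scaling of an ample divisor \cite{Bir12}.

\begin{thm}\label{thm:bounded}
Fix positive integers $d$ and $l$. The projective rationally connected klt pairs $(F,\Delta)$ of dimension $d$ with $l(K_F+\Delta)\sim0$ form a log bounded family.
\end{thm}

This is proved in \cite{RC26} assuming the existence of good minimal models for log canonical pairs, which is supplied by \cite{OAI26a,OAI26c}.

\begin{thm}[{\cite{MW}}]\label{thm:product}
Let $(Y,\Delta)$ be a projective klt pair with rational coefficients and $K_Y+\Delta\equiv0$. Then there exists a finite quasi-\'etale cover $\nu\colon F\times S\to Y$, where $F$ is rationally connected, $S$ is klt with $K_S\sim0$, and $\nu^*\Delta$ is the pullback of a divisor on $F$.
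\end{thm}

We also use the ACC for log canonical thresholds \cite{HMX14}. Finally, we use special termination \cite{Fuj07,LMT23}: under the assumption of Theorem~\ref{mainthm}, the flipping and flipped loci in a sequence of flips of a $\Q$-factorial dlt pair $(Y,\Gamma)$ of dimension $n$ are eventually disjoint from $\lfloor\Gamma\rfloor$.

\section{Valuations moved by infinitely many flips}\label{sec:moved}

We start with a compactness property.

\begin{lem}\label{lem:compact}
Let $(X,B)$ be a klt pair, and let $v_m$ be a sequence of valuations such that $A_{X,B}(v_m)$ is bounded. After passing to a subsequence, there exists a valuation $v$ with the following property: for every $\R$-Cartier divisor $G$ on a projective birational model of $X$, we have $v_m(G)=v(G)$ for $m\gg0$.
\end{lem}

\begin{proof}
It suffices to achieve $v_m(f)=v(f)$ for each $f\in\C(X)^*$ and $m\gg0$. Indeed, take an affine chart containing the generic point of the centre of $v$, on which $G$ is a combination of principal divisors. Apply the equality to generators of the coordinate ring and to the equations of these divisors.

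Let $W$ be a log resolution of $(X,B)$. As the pair is klt, we have $A_{X,B}\geq cA_W$ for some $c>0$, so $A_W(v_m)$ is bounded. Let $V\subseteq W$ be a minimal closed subset containing the centres of $v_m$ for infinitely many $m$, and pass to those $m$. Then $V$ is irreducible, and each proper closed subset of $V$ contains the centre of $v_m$ for only finitely many $m$.

If $V=W$, we take $v$ trivial. If $V$ is a divisor, then $v_m(V)\leq A_W(v_m)$ for $m\gg0$. Hence we may assume that $v_m(V)$ is a constant $k$, and we take $v=k\ord_V$. Otherwise, choose a smooth projective model $W'\to W$ which is the blowup of $V$ near its generic point. Then $A_{W'}(v_m)\leq A_W(v_m)-1$ for $m\gg0$, and we repeat the argument on $W'$. This last case can occur only finitely many times.
\end{proof}

Step~1 of the next proof is the argument of \cite{Sho04}. Step~2 takes the place of the ACC conjecture used there.

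\begin{prop}\label{pro:moved}
Suppose that \eqref{eq:mmp} is an infinite sequence of flips. Then there exists a valuation $v$ such that:
\begin{enumerate}
\item infinitely many $\pi_i$ move $v$;
\item the sequence $A_i(v)$ is bounded;
\item the centre of $v$ on each $X_i$ is a closed point.
\end{enumerate}
\end{prop}

\begin{proof}
Set $n:=\dim X_1$. Let $a_i$ be the minimum of $A_i$ over the valuations moved by $\pi_i$, and set $\alpha:=\liminf a_i$. Then $\alpha\leq n$ by Theorem~\ref{thm:lsc}. We use the following observation twice.
\begin{itemize}
\item[$(*)$] If $w$ is moved by a flip of index at least $k$, and if $\pi_i$ is the first such flip, then $a_i\leq A_i(w)=A_k(w)$.
\end{itemize}

\emph{Step 1.} We show that $a_i<\alpha$ for infinitely many $i$. Otherwise, after relabelling, $a_i\geq\alpha$ for all $i$. For each $k$, the function $A_k$ attains its minimum on the set of valuations moved by flips of index at least $k$. By $(*)$ this minimum equals $\inf_{i\geq k}a_i=\alpha$, and this infimum is attained. Hence $a_i=\alpha$ infinitely often. Consequently, there exists $d$ such that infinitely many flipping loci contain a $d$-dimensional subvariety whose generic point has minimal log discrepancy $\alpha$.

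The set
\[T_i:=\{x\in X_i\mid\mld_x(X_i,B_i)\leq\alpha+d\}\]
is closed by Theorem~\ref{thm:lsc}. By \eqref{eq:ambro}, a $d$-dimensional subvariety lies in $T_i$ if and only if the minimal log discrepancy at its generic point is at most $\alpha$. Every valuation moved by $\pi_i$ satisfies $A_{i+1}>A_i\geq\alpha$. Thus $T_{i+1}$ meets the flipped locus in dimension less than $d$.

For a scheme $T$ of finite type, let $\rho_d(T)$ be the dimension of the span of the classes of $d$-dimensional subvarieties in the Borel--Moore homology $H^{\rm BM}_{2d}(T,\Q)$. Let $U_i$ be the complement of the flipping locus in $T_i$; it is also the complement of the flipped locus in $T_{i+1}$. Restriction to an open subset is surjective on cycle classes, and it is injective when the complement has dimension less than $d$. Therefore,
\[\rho_d(T_{i+1})=\rho_d(U_i)\leq\rho_d(T_i).\]
The inequality is strict whenever $T_i\setminus U_i$ contains a $d$-dimensional subvariety, because its class in the projective scheme $T_i$ is non-zero. This happens infinitely often, a contradiction.

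\emph{Step 2.} By Step~1 there are indices $i_m\to\infty$ and valuations $v_m$ moved by $\pi_{i_m}$ with $A_{i_m}(v_m)<\alpha$. Passing to a subsequence, we may assume that $A_1(v_m)$ is a constant $b$, and that there exists $v$ as in Lemma~\ref{lem:compact}. The function $A_i-A_1$ is the order of a divisor on a common resolution. Hence for each fixed $i$ we have
\begin{equation}\label{eq:limit}
b_i:=b+A_i(v)-A_1(v)=A_i(v_m)<\alpha\quad\text{for }m\gg0.
\end{equation}
This gives (2).

If (1) failed, then $b_k$ would be a constant $b'<\alpha$ for $k\gg0$. Fix such a $k$. For $m\gg0$ the valuation $v_m$ is moved by a flip of index at least $k$, so $(*)$ and \eqref{eq:limit} give an index $i\geq k$ with $a_i\leq b'$. As $k$ is arbitrarily large, this contradicts the definition of $\alpha$.

\emph{Step 3.} We may assume that $v=\ord_E$, where $E$ is a prime divisor on a smooth model $W$. Let $y\in E$ be a very general point. Near $y$, each map $W\dashrightarrow X_i$ is a morphism, and the crepant pullback of $(X_i,B_i)$ is $\big(W,(1-A_i(v))E\big)$. Let $w$ be the valuation given by the blowup of $y$. Then $A_i(w)=A_i(v)+n-1$ for all $i$, so $w$ satisfies (1), (2) and (3).
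\end{proof}

\section{Calabi--Yau pairs}\label{sec:CY}

In this section we prove Theorem~\ref{thm:CY}. The idea of proving that log discrepancies are discrete along an MMP goes back to \cite{HQZ25}, where it is applied to big boundaries.

\begin{prop}\label{pro:discrete}
Let $(Y,\Delta)$ be a projective $\Q$-factorial klt pair with $K_Y+\Delta\equiv0$, and let $0\leq B\leq\Delta$. Then there exists a locally finite set $\Lambda\subseteq\R$ with the following property. If $Y\dashrightarrow Y'$ is an isomorphism in codimension one to a projective $\Q$-factorial variety, and if $B'$ is the strict transform of $B$, then all log discrepancies of $(Y',B')$ belong to $\Lambda$.
\end{prop}

\begin{proof}
The map $Y\dashrightarrow Y'$ is crepant for $(Y,\Delta)$, so $(Y',B')$ is klt.

\emph{Step 1.} Numerical triviality is defined by rational affine equations on the coefficients of $\Delta$. Hence there exists a rational divisor $\Delta^\circ\geq0$ with the same support as $\Delta$ such that $(Y,\Delta^\circ)$ is klt and $K_Y+\Delta^\circ\equiv0$. By Theorem~\ref{thm:good} we have $K_Y+\Delta^\circ\sim_\Q0$.

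Let $\nu\colon F\times S\to Y$ be the cover given by Theorem~\ref{thm:product} for $(Y,\Delta^\circ)$. Since $\Supp B\subseteq\Supp\Delta^\circ$, the divisors $\nu^*\Delta^\circ$ and $\nu^*B$ are pullbacks of divisors $\Delta_F$ and $B_F$ on $F$. Fix $l$ such that $l(K_F+\Delta_F)\sim0$. None of these choices depends on $Y'$.

\emph{Step 2.} Let $\nu'\colon\widetilde Y\to Y'$ be the normalisation of $Y'$ in $\C(F\times S)$. Then $\nu'$ is quasi-\'etale, and $F\times S\dashrightarrow\widetilde Y$ is an isomorphism in codimension one. We claim that $\widetilde Y$ is also a product.

Let $H$ be a sufficiently divisible multiple of the pullback of an ample divisor on $Y'$. Then $H$ is very ample, and its strict transform on $F\times S$ is Cartier because $Y$ is $\Q$-factorial. Since $H^1(F,\mathcal O_F)=0$, the corresponding line bundle has the form $L_F\boxtimes L_S$. By the K\"unneth formula, its complete linear system defines the product of the maps given by $|L_F|$ and $|L_S|$, followed by the Segre embedding. Thus $\widetilde Y=F'\times S'$, where $F'$ and $S'$ are the images of these two maps.

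It follows that $F'$ and $S'$ are normal, and that $F\dashrightarrow F'$ and $S\dashrightarrow S'$ are isomorphisms in codimension one. In particular, $K_{S'}\sim0$ and $l(K_{F'}+\Delta_{F'})\sim0$, and both $S'$ and $(F',\Delta_{F'})$ are klt. As $Y'$ varies, the pairs $(F',\Delta_{F'})$ are log bounded by Theorem~\ref{thm:bounded}. Moreover, $(F',B_{F'})\times S'$ is the crepant pullback of $(Y',B')$, so $(F',B_{F'})$ is a klt pair.

\emph{Step 3.} Set $d:=\dim F$. After a stratification and finite base changes, the bounded family has a simultaneous log resolution whose exceptional and boundary components have irreducible fibres. This gives log resolutions $g\colon W\to F'$, and we write
\[K_W+\sum e_jE_j=g^*(K_{F'}+B_{F'}).\]
We claim that the numbers $e_j$ belong to a finite set independent of $Y'$.

This is clear if $E_j$ is not exceptional. Let $P$ be the pullback of a very ample divisor on $F'$, and let $L$ be very ample on $W$, both chosen in families. For each exceptional $E_k$ set $d_k:=\dim g(E_k)$, which we may assume to be constant on each stratum. Then
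\begin{equation}\label{eq:system}
\Big(K_W+\sum e_jE_j\Big)\cdot E_k\cdot P^{d_k}\cdot L^{d-2-d_k}=0.
\end{equation}
The intersection numbers in this linear system are constant on each stratum. So it suffices to see that the system determines the exceptional coefficients.

Let $\Xi\neq0$ be an exceptional divisor solving the homogeneous system, and let $r$ be the largest $d_k$ among its components. Consider a general surface cut out by $r$ members of $|P|$ and $d-2-r$ members of $|L|$. It misses the components with $d_k<r$. Thus $\Xi$ restricts to a non-zero divisor which is contracted by $g$ and has self-intersection zero. This contradicts the negative definiteness of exceptional curves, and the claim follows.

\emph{Step 4.} Let $\Sigma$ be the additive monoid generated by $1$ and by all the numbers $1-e_j$. There are finitely many generators and they are positive, so $\Sigma$ is locally finite. The log discrepancies of prime divisors over $S'$ are positive integers, since $S'$ is klt and $K_{S'}$ is Cartier. Using the product of $W$ with a log resolution of $S'$, we see that all log discrepancies of $(F',B_{F'})\times S'$ lie in $\Sigma$.

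Under $\nu'$, log discrepancies are multiplied by ramification indices, which are at most $\deg\nu$; see \cite[proof of Proposition~5.20]{KM98}. We may therefore take $\Lambda:=\frac1{(\deg\nu)!}\Sigma$.
\end{proof}

Note that the proof uses no boundedness of the varieties $S'$.

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
Each step of the MMP is crepant for $(X,\Delta)$, so the assumptions are preserved. Suppose that there is an infinite sequence of flips, and let $v$ be as in Proposition~\ref{pro:moved}. Then $A_i(v)$ takes infinitely many values in a bounded interval, which contradicts Proposition~\ref{pro:discrete}.
\end{proof}

\section{Special termination}\label{sec:specterm}

The following statement is where we use the assumption in lower dimensions. The method is that of Birkar \cite{Bir07}, who treats the case $G_1\sim_\R K_{X_1}+B_1$. Tran \cite[Proposition~2.4]{Tra26} applies it to a fibre of a morphism to a curve. We need only a sign condition on $G_1$.

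\begin{prop}\label{pro:specterm}
Assume the termination of flips for projective $\Q$-factorial dlt pairs of dimension at most $n-1$. Let \eqref{eq:mmp} be a sequence of flips in dimension $n$, and let $v$ be a valuation moved by infinitely many of them. Let $G_1\geq0$ be a divisor whose strict transforms satisfy $G_i\cdot R_i\leq0$ for all $i$. Then $v(G_i)=0$ for $i\gg0$.
\end{prop}

\begin{proof}
The sequence $v(G_i)$ is non-increasing by \eqref{eq:change}. Thus, in a counterexample we have $v(G_i)>0$ for all $i$.

\emph{Step 1.} Suppose that there is a counterexample, and let $I$ be the finite set of the coefficients of $B_1$ and $G_1$. For every $t\geq0$, each $\pi_i$ is a flip for $K_{X_i}+B_i+tG_i$. So the thresholds $\lct(X_i,B_i;G_i)$ do not decrease, and by \cite{HMX14} they are eventually equal to some $t>0$. By \cite{HMX14} again, among all counterexamples of dimension $n$ with coefficients in $I$ we may choose one for which $t$ is maximal. After relabelling, all pairs $(X_i,B_i+tG_i)$ are log canonical.

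By \cite[Lemma~2.9]{LX25}, these flips lift to an MMP of $\Q$-factorial dlt pairs $(Y_j,\Gamma_j)$. More precisely, there are indices $j(i)$ and dlt blowups
\[h_i\colon(Y_{j(i)},\Gamma_{j(i)})\to(X_i,B_i+tG_i)\]
such that the steps from $j(i)$ to $j(i+1)$ are over the base $Z_i$ of $\pi_i$. The log discrepancy of $v$ increases infinitely often, so infinitely many steps move $v$.

By special termination and by relabelling, we may assume that all steps are flips whose flipping and flipped loci are disjoint from $\lfloor\Gamma_j\rfloor$. Then $v(\lfloor\Gamma_j\rfloor)$ is constant. It vanishes at any step which moves $v$, hence
\begin{equation}\label{eq:floor}
v(\lfloor\Gamma_j\rfloor)=0\quad\text{for all }j.
\end{equation}

\emph{Step 2.} Write
\[\Gamma_j=\lfloor\Gamma_j\rfloor+B_j'+tG_j',\]
where $B_j'$ and $G_j'$ are obtained from the strict transforms of $B_1$ and $G_1$ by deleting the components of $\lfloor\Gamma_j\rfloor$. Their coefficients lie in $I$, and the pair $(Y_j,B_j'+tG_j')$ is klt.

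Fix $i$, and let $\mu_i\geq0$ be as in \eqref{eq:change}. All $h_i$-exceptional divisors are components of $\lfloor\Gamma_{j(i)}\rfloor$. Hence for $j=j(i)$, modulo divisors supported on $\lfloor\Gamma_j\rfloor$, we have
\[K_{Y_j}+B_j'\sim_{\R,Z_i}\frac{1}{1+t\mu_i}(K_{Y_j}+\Gamma_j),
\qquad
G_j'\sim_{\R,Z_i}\frac{\mu_i}{1+t\mu_i}(K_{Y_j}+\Gamma_j).\]
These relations persist along the MMP over $Z_i$. The flipping curves miss $\lfloor\Gamma_j\rfloor$. Therefore, every step is a flip of the klt pair $(Y_j,B_j')$, and $G_j'$ is non-positive on its ray.

By \eqref{eq:floor} we have $v(G'_{j(i)})=v(G_i)>0$ for all $i$, and hence $v(G_j')>0$ for all $j$ by monotonicity. We have thus obtained another counterexample with coefficients in $I$. Its threshold is larger than $t$, because $(Y_j,B_j'+tG_j')$ is klt. This contradicts the choice of $t$.
\end{proof}

\section{Proof of the main result}\label{sec:mainresult}

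\begin{proof}[Proof of Theorem~\ref{mainthm}]
Suppose that \eqref{eq:mmp} is an infinite sequence of flips dominated by $\Delta_1$, and set $D_i:=K_{X_i}+\Delta_i$. Since $D_i\cdot R_i\leq0$, every pair $(X_i,\Delta_i)$ is klt. Let $v$ be as in Proposition~\ref{pro:moved}, and let $x_i\in X_i$ be its centre.

\emph{Step 1.} By Theorem~\ref{thm:good} there exists $G_1\in|D_1|_\R$. Let $G_1'\in|D_1|_\R$ be arbitrary. By \eqref{eq:change} the difference $v(G_i')-v(G_i)$ does not depend on $i$. Both terms vanish for $i\gg0$ by Proposition~\ref{pro:specterm}, so $v(G_i')=v(G_i)$ for all $i$. After relabelling we may assume that $v(G_i)=0$ for all $i$. It follows that
\begin{equation}\label{eq:avoid}
x_i\notin\Supp G'\quad\text{for every }i\text{ and every }G'\in|D_i|_\R.
\end{equation}

\emph{Step 2.} We claim that $|D_1|_\R=\{G_1\}$. Otherwise, take another element $G'$ and write
\[G'-G_1=\sum r_k\ddiv f_k,\]
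where the $f_k$ are non-constant rational functions and the $r_k$ are linearly independent over $\Q$. Then each $\ddiv f_k$ is supported on $\Supp(G_1+G')$. By \eqref{eq:avoid}, the function $f:=f_1$ is regular at $x_1$. The function $f-f(x_1)$ has the same poles as $f$. Hence, for small $\varepsilon>0$, the divisor
\[\tfrac12(G_1+G')+\varepsilon\ddiv\big(f-f(x_1)\big)\]
belongs to $|D_1|_\R$ and passes through $x_1$. This contradicts \eqref{eq:avoid}.

\emph{Step 3.} By Step~2 we have $|D_i|_\R=\{G_i\}$ for every $i$. Run a $D_i$-MMP with scaling of an ample divisor. By Theorem~\ref{thm:good} it ends with a good minimal model
\[\varphi_i\colon(X_i,\Delta_i)\dashrightarrow(Y_i,\Delta_{Y_i}).\]
The divisor $K_{Y_i}+\Delta_{Y_i}$ is semiample and has a unique effective representative. Thus $K_{Y_i}+\Delta_{Y_i}\sim_\R0$ and $(\varphi_i)_*G_i=0$; in other words, $G_i=N_\sigma(D_i)$.

The exceptional locus of each step of this MMP lies in the support of the strict transform of $G_i$. Hence $\varphi_i$ is an open embedding on $X_i\setminus\Supp G_i$, and it contracts precisely the components of $G_i$. In particular, all $Y_i$ are projective, $\Q$-factorial, and isomorphic to $Y_1$ in codimension one.

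Set $B_{Y_i}:=(\varphi_i)_*B_i$, so that $0\leq B_{Y_i}\leq\Delta_{Y_i}$. By \eqref{eq:avoid}, the map $\varphi_i$ is an isomorphism near $x_i$, and so
\[A_i(v)=A_{Y_i,B_{Y_i}}(v)\quad\text{for all }i.\]
By Proposition~\ref{pro:discrete}, applied to $(Y_1,\Delta_{Y_1})$ and $B_{Y_1}$, these numbers lie in a locally finite set. On the other hand, by the choice of $v$ they are bounded and take infinitely many values. This contradiction finishes the proof.
\end{proof}

\begin{rem}
Steps~1 and~2 use only that $|D_1|_\R\neq\emptyset$ and that $D_i\cdot R_i\leq0$. Thus, under the assumption of Theorem~\ref{mainthm}, a sequence of klt flips in dimension $n$ terminates whenever some divisor $D$, for which $|D|_\R$ has at least two elements, is non-positive on all its rays.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:scaling}]
Suppose that the MMP is infinite, and let $1\geq\lambda_1\geq\lambda_2\geq\cdots$ be its nef thresholds. Then $K_{X_i}+B_i+\lambda_iC_i$ is nef and trivial on $R_i$, and $C_i\cdot R_i>0$. After relabelling, all steps are flips.

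Set $\lambda:=\lim\lambda_i$ and $\Delta_1:=B_1+\lambda C_1$. The pair $(X_1,\Delta_1)$ is klt, and
\[(K_{X_i}+\Delta_i)\cdot R_i=(\lambda-\lambda_i)\,C_i\cdot R_i\leq0.\]
Each divisor $K_{X_1}+B_1+\lambda_iC_1$ is the strict transform of a nef divisor, so the limit $K_{X_1}+\Delta_1$ is pseudoeffective. The MMP is therefore dominated, which contradicts Theorem~\ref{mainthm}.
\end{proof}

\end{document}
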